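\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\from}{\colon}
\newcommand{\demph}[1]{\textbf{#1}}
\newcommand{\such}{\mathrel{|}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\Cl}{\mathcal{B}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\res}{{\restriction}}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\title{Null sequences and the Keisler--Tarski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
A cardinal $\kappa$ is sequential if some function $2^\kappa \to \reals$ is sequentially continuous but not continuous. A probability measure defined on all subsets of $\kappa$ and vanishing on points is such a function, and Keisler and Tarski asked whether every sequential cardinal carries such a measure. We construct a transfinite version of Talagrand's exhaustive submeasure that is compatible with iterated integration. Forcing with it shows that, if a measurable cardinal is consistent, then it is consistent that the continuum is sequential and that there are no real-valued measurable cardinals.
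\end{abstract}

\section{Introduction}
\label{sec:intro}

Countable additivity combines two conditions. One is algebraic: the measure of a disjoint union of two sets is the sum of their measures. The other concerns limits: if a sequence of sets shrinks to nothing, then their measures tend to zero.

Avery's description of the Giry monad as a codensity monad \cite{avery} keeps these conditions apart. A probability measure on $\Omega$ is regarded there as an operator taking functions $\Omega \to I$ to elements of the unit interval $I$. Naturality with respect to the finite powers of $I$ makes the operator affine and \emph{weakly averaging}, which means that it sends each constant function to its value. One further convex set, the set $d_0$ of null sequences in $I$, makes it send null sequences to null sequences, and this alone accounts for countable additivity. We show that the condition imposed by $d_0$ can have non-trivial solutions in a universe of sets where the conditions taken together have only trivial ones.

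The question is an old one. Call a cardinal $\kappa$ \demph{sequential} if some function $2^\kappa \to \reals$ is sequentially continuous but not continuous. Mazur \cite{mazur} proved that no cardinal below the first weakly inaccessible is sequential. Say that a set \demph{carries a measure} if there is a countably additive probability measure on its power set that vanishes on points. The least cardinal carrying a measure is the least real-valued measurable cardinal. Every cardinal carrying a measure is sequential, and Keisler and Tarski \cite{keislerTarski} asked in 1964 whether the converse holds.

Antonovskii and Chudnovsky \cite{antonovskiiChudnovsky} showed that it does under Martin's axiom. The problem was studied further by Plebanek \cite{plebanek}, and by Balcar and Hu\v{s}ek \cite{balcarHusek}, who proved that a cardinal is sequential precisely when its power set has a non-zero Maharam submeasure vanishing on points. Uspenskij \cite{uspenskij} gives a recent account, with the consequences for topological groups. To my knowledge the problem has remained open. Our main result (Theorem~\ref{thm:main}) is that a negative answer is consistent, relative to a measurable cardinal. This hypothesis is necessary, since the null ideal of a Maharam submeasure is $\sigma$-saturated and so yields an inner model with a measurable cardinal \cite{solovay}.

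For abstract Boolean algebras in place of power sets, the corresponding question is Maharam's problem. Talagrand \cite{talagrand} solved it in the negative, building on work of Roberts \cite{roberts} and Farah \cite{farah}. Further examples, of arbitrarily high countable rank, are due to Perovi\'c and Veli\v{c}kovi\'c \cite{perovicVelickovic}. One would like to substitute such an algebra for the measure algebra in Solovay's construction of a real-valued measurable cardinal \cite{solovay}. However, these examples are countably generated. Solovay's method needs a submeasure on a product of measurably many factors, together with a way of integrating out a final segment of the factors while the others are held fixed.

Respecting null sequences has nothing to do with being affine, and it is preserved by composition of operators. We construct the required function as a composite of two operators, an ultrapower and a conditional submeasure, and verify the null sequence condition for each. The submeasure also has a one-sided property resembling the weakly averaging condition of \cite{avery}: if all the sections of a set have size at most $r$, then so does the set (Lemma~\ref{lem:average}).

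Several features of the construction are taken from \cite{roberts, farah, talagrand}: sets that are small because they have many holes, a hierarchy of submeasures in which each level judges the holes of the one before, weights that are small negative powers of the number of holes, and a final passage to an ultrafilter limit. The new feature is that the cost of a covering is a function on the space, and we minimise its maximum. This gives the weakly averaging property, from which exhaustivity follows by a short transfinite induction. It also calls for a different proof that the submeasure is non-zero (Proposition~\ref{prop:nonzero}). We do not assume Talagrand's theorem.

\paragraph*{Conventions:}
We work in ZFC, and identify $2^\kappa$ with the power set of $\kappa$. The characteristic function of $A$ is written $\chi_A$. An \emph{interval} is a non-empty set of ordinals of the form $[c,d)$. A \emph{real} is an element of $2^\nat$, and a set of reals is \emph{null} if it is null for the usual product measure.

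\section{The submeasures}
\label{sec:sub}

This section defines a family of submeasures on a well-ordered product of finite sets, and shows that they do not vanish.

\begin{defn}
A \demph{submeasure} on a Boolean algebra is an order-preserving function $\nu$ to $[0,\infty)$ such that $\nu(0) = 0$ and $\nu(b \vee b') \leq \nu(b) + \nu(b')$. It is
\begin{itemize}
\item \demph{exhaustive} if $\nu(b_n) \to 0$ for every disjoint sequence $(b_n)$, and
\item a \demph{Maharam submeasure} if the algebra is $\sigma$-complete and $\nu(b_n) \to 0$ for every decreasing sequence $(b_n)$ with meet $0$.
\end{itemize}
\end{defn}

Fix an ordinal $\theta$ and non-empty finite sets $T_\xi$ for $\xi < \theta$, and let $T = \prod_{\xi<\theta} T_\xi$. We think of the ordinals as times. For $a \leq b \leq \theta$, let $\Cl[a,b)$ be the algebra of subsets of $T$ determined by finitely many coordinates $\xi$ with $a \leq \xi < b$, and let $\Cl = \Cl[0,\theta)$.

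Write $x *_a y$ for the point of $T$ that agrees with $x$ below $a$ and with $y$ from $a$ onwards. The \demph{section} of $B \in \Cl$ at $x$ and $a$ is
\[
B_{x,a} = \{ y \in T \such x *_a y \in B \} \in \Cl[a,\theta).
\]
As $x$ varies, $B_{x,a}$ takes finitely many values, each of them on a set in $\Cl[0,a)$.

We need some constants. For $k \geq 1$, put
\[
\gamma_k = 1 - 2^{-k}, \qquad h_k = 2^{-k-2}, \qquad R_k = 2^{k+5}, \qquad L_k = 4R_k/h_k.
\]
For each $l \geq 1$, choose $\rho_l \in (0,1/2]$ such that $(2R_k)^{\rho_l} \leq \gamma_{k+1}/\gamma_k$ for all $k < l$. Then choose an integer $N_l \geq 2^{l/\rho_l} L_l R_l$, and let
\[
w_l(n) = 2^{-l} (N_l/n)^{\rho_l} \qquad (1 \leq n \leq N_l).
\]
We use only the following consequences of these choices.
\begin{enumerate}[(W1)]
\item We have $w_l(n) \geq 2^{-l}$, and if $w_l(n) < 1$ then $n \geq L_l R_l$.
\item If $n/3 \leq m \leq n$ then $w_l(m) \leq 2 w_l(n)$.
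\item If $k < l$ and $n/(2R_k) \leq m \leq n$ then $w_l(m) \leq (\gamma_{k+1}/\gamma_k)\, w_l(n)$.
\end{enumerate}

\begin{defn}
\label{defn:trap}
Fix $p \geq 1$. We define functions
\[
\phi^a_{k,p} \from \Cl[a,\theta) \to [0,\infty] \qquad (a \leq \theta,\ 1 \leq k \leq p+1)
\]
by downward recursion on $k$. For $1 \leq l \leq p$, a \demph{trap} of \demph{level} $l$ \demph{over} $a$ is a tuple $\tau = (X, A, t, \mathcal{I})$ such that
\begin{itemize}
\item $a \leq t \leq \theta$, $A \in \Cl[a,t)$, $X \in \Cl[a,\theta)$ and $X \subseteq A$,
\item $\mathcal{I}$ is a set of $n$ disjoint intervals contained in $[t,\theta)$, where $1 \leq n \leq N_l$, and
\item for every $[c,d) \in \mathcal{I}$ and $x \in T$ there is a set $C \in \Cl[c,d)$, called an \demph{exit}, with
\[
\phi^c_{l+1,p}(C) > h_l \quad \text{and} \quad C \cap X_{x,c} = \emptyset.
\]
\end{itemize}
The \demph{weight} of $\tau$ is $w_\tau = w_l(n)$. We write $X_\tau$, $A_\tau$, $t_\tau$ and $n_\tau$ for the other data. A finite family $\mathcal{F}$ of traps \demph{covers} $B$ if $B \subseteq \bigcup_{\tau \in \mathcal{F}} X_\tau$, and its \demph{cost} is
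\[
\max_{x \in T} \sum_{\tau \in \mathcal{F}} w_\tau \chi_{A_\tau}(x).
\]
Let $\phi^a_{k,p}(B)$ be the infimum of the costs of the finite families that cover $B$ and consist of traps over $a$ with levels $l$ satisfying $k \leq l \leq p$.
\end{defn}

In particular, $\phi^a_{p+1,p}(B) = \infty$ for all non-empty $B$. Informally, a trap is set at time $t$ if the past belongs to $A$, and it is paid for only in that event.

Each $\phi^a_{k,p}$ is order-preserving, subadditive and zero on $\emptyset$, and $\phi^a_{1,p} \leq \phi^a_{k,p}$. A trap remains a trap if $X$ and $A$ are both intersected with a member of $\Cl[a,t)$. We always discard traps with $A = \emptyset$, so that in a family of cost less than $1$ every weight is less than $1$, and (W1) applies.

\begin{lem}
\label{lem:restrict}
Let $(X,A,t,\mathcal{I})$ be a trap over $a$, let $b \geq a$ and let $x \in T$. Let $\mathcal{J} \subseteq \mathcal{I}$ be a non-empty set of intervals contained in $[b,\theta)$, the last of which ends at $e$. Put
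\[
X' = \{ y \in T \such x *_b y \text{ agrees below $e$ with some point of } X \}.
\]
Then $X' \in \Cl[b,e)$ and $X' \supseteq X_{x,b}$, and $(X', A_{x,b}, \max(t,b), \mathcal{J})$ is a trap over $b$ of the same level.
\end{lem}

\begin{proof}
The first two claims are clear, and $X' \subseteq A_{x,b}$ because $t < e$. Let $[c,d) \in \mathcal{J}$ and $y \in T$, and let $C$ be an exit for the original trap on $[c,d)$ at the point $x' = x *_b y$. Suppose that $u \in C \cap X'_{y,c}$. Then $x' *_c u$ agrees below $e$ with some $z \in X$. Since $z$ agrees with $x'$ below $c$ and with $u$ on $[c,d)$, we have $z \in X_{x',c} \cap C$, a contradiction. So $C$ is an exit for $X'$ at $y$.
\end{proof}

We call this trap the \demph{restriction} of the original one to $(x, b, \mathcal{J})$.

\begin{prop}
\label{prop:nonzero}
For all $a \leq \theta$ and $1 \leq k \leq p+1$, we have $\phi^a_{k,p}(T) \geq \gamma_k$.
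\end{prop}

\begin{proof}
We use downward induction on $k$, the case $k = p+1$ being trivial. Let $k \leq p$, and write $h$, $R$ and $L$ for $h_k$, $R_k$ and $L_k$. Take a finite family of traps over $a$, with levels between $k$ and $p$ and cost less than $\gamma_k$. We must find a point $x$ lying in none of the sets $X_\tau$.

Call a trap in the family \emph{low} if its level is $k$, and \emph{high} otherwise. For a high trap $\tau$ of level $l$, put
\[
m_\tau = \lceil n_\tau/(2R) \rceil \quad \text{and} \quad w'_\tau = w_l(m_\tau).
\]
By (W3),
\begin{equation}
\label{eqn:high}
\sum_{\tau \text{ high}} w'_\tau \chi_{A_\tau} < \gamma_{k+1} < 1
\end{equation}
everywhere on $T$.

We choose the coordinates of $x$ below $a$ arbitrarily, and the rest in finitely many consecutive segments. Suppose that $x$ has been chosen below $s$. A trap $\tau$ is \emph{set by time $s$} if $t_\tau \leq s$ and $x \in A_\tau$. A low trap is \emph{live} at time $s$ if it is set by then and $(X_\tau)_{x,s} \neq \emptyset$. These conditions involve only the coordinates already chosen. A chosen segment $[s,s')$ is \emph{safe} if $(X_\tau)_{x,s'} = \emptyset$ for every high trap $\tau$ with at least $m_\tau$ intervals inside $[s,s')$. There are two ways of producing safe segments.

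\medskip
\emph{Free moves.} Let $x$ be chosen below $s$. For each high trap $\tau$ with at least $m_\tau$ intervals inside $[s,\theta)$, let $\tau'$ be its restriction to $(x,s,\mathcal{J})$, where $\mathcal{J}$ consists of the first $m_\tau$ of those intervals. By \eqref{eqn:high}, the traps $\tau'$ form a family of cost less than $\gamma_{k+1}$. By the inductive hypothesis, some $y$ lies outside every $X_{\tau'}$. If we let $x$ follow $y$ from $s$ until any time $s'$, then $[s,s')$ is safe, by the definition of $X_{\tau'}$.

\medskip
\emph{Exit moves.} Let $[c,d)$ be an interval of a low trap $\sigma$, let $x$ be chosen below $c$, and let $C$ be a corresponding exit. Let $\mathcal{S}$ be the set of high traps $\tau$ with at least $m_\tau$ intervals inside $[c,d)$, and form their restrictions $\tau'$ as above, with $c$ in place of $s$. For $u \in [c,d)$, define the \emph{load}
\[
W_u(y) = \sum \{ w'_\tau \such \tau \in \mathcal{S},\ t_\tau \leq u,\ x *_c y \in A_\tau \}.
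\]
It depends on finitely many coordinates of $y$, all at least $c$ and less than $u$. Modify each $\tau'$ by intersecting $X_{\tau'}$ and $A_{\tau'}$ with
\[
\{ y \such W_{t_{\tau'}}(y) \leq h \}.
\]
The modified family has cost at most $h$. Indeed, if $u$ is the largest of the times $t_{\tau'}$ among the modified traps contributing to the cost at $y$, then their total weight is at most $W_u(y) \leq h$.

Since $\phi^c_{k+1,p}(C) > h$, some $y \in C$ is not covered by the modified family. Let $x$ follow $y$ from $c$ until a time $s' \leq d$ such that $W_u(y) \leq h$ whenever $c \leq u < s'$. Then $[c,s')$ is safe: a high trap $\tau$ with at least $m_\tau$ intervals inside it belongs to $\mathcal{S}$ and has $t_{\tau'} < s'$, so $y$ lies outside the unmodified set $X_{\tau'}$. If $s' = d$, then in addition $(X_\sigma)_{x,d} = \emptyset$, because $y \in C$.

\medskip
\emph{Rounds.} We arrange these moves in rounds, starting at time $a$ and continuing until time $\theta$ is reached. Consider a round beginning at time $s$. If no low trap is live, we make a free move towards $\theta$.

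Otherwise, consider for each live low trap its first $L$ intervals inside $[s,\theta)$. (We check below that these exist.) Let $\sigma$ be a live low trap whose $L$th interval ends earliest. A high trap $\tau$ has $m_\tau$ or more intervals inside at most $2R$ of these $L$ intervals of $\sigma$. So by \eqref{eqn:high} and averaging, one of them, say $[c,d)$, satisfies
\begin{equation}
\label{eqn:old}
\sum \{ w'_\tau \such \tau \in \mathcal{S},\ \tau \text{ is set by time } s \} \leq 2R/L = h/2,
\end{equation}
where $\mathcal{S}$ is defined from $[c,d)$ as before. We make a free move from $s$ to $c$, followed by an exit move for $\sigma$ from $c$ towards $d$.

In either case, the round is cut short as soon as one of the following happens:
\begin{enumerate}[(i)]
\item we reach a time $u > s$ at which a new low trap is set;
\item during the exit move, we reach a time $u \in [c,d)$ with $W_u(y) > h$.
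\end{enumerate}
Thus each round produces at most two segments, and they are safe.

\medskip
\emph{Counting.} By (W1), fewer than $2^k$ low traps are ever set. So fewer than $2^k$ rounds end by (i). Fewer than $2^k$ rounds end with a completed exit move, since each such round permanently stops a low trap from being live. If a round ends by (ii), then by \eqref{eqn:old} the high traps newly set during it have total $w'$-weight greater than $h/2$. By \eqref{eqn:high}, this happens fewer than $2/h = 2^{k+3}$ times. Any other round is a free move reaching $\theta$. Hence at most $2^{k+4} = R/2$ rounds are ever completed.

A low trap is set either at time $a$ or at the end of a round, and all its intervals then lie in the future. By (W1) there are at least $LR$ of them. A round that begins with this trap live ends no later than the end of its next $L$ intervals, by the choice of $\sigma$. So the round removes at most $L$ of its intervals from the future. Consequently, at time $a$ and at the end of every round, each live low trap has at least $L$ intervals remaining. This justifies the description of the rounds. It also shows that no low trap is live at time $\theta$, so $x \notin X_\tau$ for every low $\tau$.

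Finally, let $\tau$ be high, so that $n_\tau \geq 2R$ by (W1). We have divided the times from $a$ to $\theta$ into at most $R$ safe segments. Fewer than $R$ intervals of $\tau$ meet more than one segment, so some segment contains at least $(n_\tau - R)/R \geq n_\tau/(2R)$ of them. It therefore contains at least $m_\tau$, and so $x \notin X_\tau$.
\end{proof}

It remains to remove the dependence on $p$.

\begin{defn}
Fix a non-principal ultrafilter $\mathcal{U}$ on $\nat$. For $a \leq \theta$, $k \geq 1$ and $B \in \Cl[a,\theta)$, let
\[
\nu^a_k(B) = \lim_{p \to \mathcal{U}} \min\bigl(1, \phi^a_{k,p}(B)\bigr).
\]
Write $\nu^a = \nu^a_1$ and $\nu = \nu^0$.
\end{defn}

These are submeasures satisfying $\nu^a \leq \nu^a_k$, and $\nu^a(T) \geq 1/2$ by Proposition~\ref{prop:nonzero}. The phrase ``for most $p$'' will mean ``for all $p$ in some member of $\mathcal{U}$''.

\section{Iterated integration}
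\label{sec:iter}

The function $x \mapsto \nu^a(B_{x,a})$ can be regarded as the result of integrating $\chi_B$ over the coordinates from $a$ onwards. We first compare this function with $\nu(B)$ in both directions, and then prove that $\nu$ is exhaustive. The first comparison is the weakly averaging property, in a form that allows the time $a$ to depend on the past.

\begin{lem}
\label{lem:average}
For $1 \leq i \leq r$, let $A_i \in \Cl[0,a_i)$ and $B_i \in \Cl[a_i,\theta)$. If the $A_i$ are disjoint, then
\[
\nu\Bigl( \bigcup_{i} (A_i \cap B_i) \Bigr) \leq \max_i \nu^{a_i}(B_i).
\]
\end{lem}

\begin{proof}
Fix $p$, and for each $i$ take a family of traps over $a_i$ covering $B_i$. Replace each trap $(X,A,t,\mathcal{I})$ of the $i$th family by $(X \cap A_i, A \cap A_i, t, \mathcal{I})$, which is a trap over $0$. The new traps together cover the union. As the $A_i$ are disjoint, their cost is at most the largest of the original costs. So the inequality holds for the functions $\phi^a_{1,p}$, and it passes to the limit.
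\end{proof}

\begin{lem}
\label{lem:markov}
Let $B \in \Cl$ and $b \leq \theta$. If $\nu(B) < \epsilon$, then
\[
\nu \{ x \such \nu^b(B_{x,b}) > 2\epsilon \} \leq 2\epsilon.
\]
\end{lem}

\begin{proof}
We may assume that $\epsilon < 1$. Call the displayed set $D$. Since $B$ has finitely many sections at $b$, for most $p$ we have both $\phi^0_{1,p}(B) < \epsilon$ and $\phi^b_{1,p}(B_{x,b}) > 2\epsilon$ for all $x \in D$. Fix such a $p$, and a family of cost less than $\epsilon$ covering $B$.

Each trap in the family has at least three intervals, and at most one of them straddles $b$. So at least a third of its intervals lie below $b$, or else at least a third lie in $[b,\theta)$. Apply Lemma~\ref{lem:restrict} at time $0$ to the traps of the first kind, keeping the intervals below $b$. By (W2), we obtain a set $Z \in \Cl[0,b)$ with $\phi^0_{1,p}(Z) \leq 2\epsilon$ that contains $X_\tau$ for each such trap $\tau$.

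Now let $x \notin Z$. Restrict each remaining trap to $(x,b,\mathcal{J})$, where $\mathcal{J}$ is the set of its intervals in $[b,\theta)$. The restrictions cover $B_{x,b}$ at cost at most $2\epsilon$, so $x \notin D$. Hence $\phi^0_{1,p}(D) \leq 2\epsilon$ for most $p$.
\end{proof}

Our other source of small sets comes straight from the definition.

\begin{lem}
\label{lem:exits}
Let $X \in \Cl$, and let $\mathcal{I}$ be a set of $N_k$ disjoint intervals in $[0,\theta)$. Suppose that for every $[c,d) \in \mathcal{I}$ and $x \in T$ there is some $C \in \Cl[c,d)$ disjoint from $X_{x,c}$ with $\nu^c_{k+1}(C) > h_k$. Then $\nu(X) \leq 2^{-k}$.
\end{lem}

\begin{proof}
Only finitely many sets $C$ are needed. So for most $p$, the tuple $(X,T,0,\mathcal{I})$ is a trap of level $k$, and its weight is $2^{-k}$.
\end{proof}

\begin{prop}
\label{prop:exhaustive}
The submeasure $\nu$ is exhaustive.
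\end{prop}

\begin{proof}
We begin with an observation. If $\nu$ is exhaustive on a subalgebra containing sets $P_0, P_1, \ldots$, then
\begin{equation}
\label{eqn:cauchy}
\lim_{m \to \infty} \ \sup_i \ \nu\Bigl( P_i \setminus \bigcup_{r \leq m} P_r \Bigr) = 0.
\end{equation}
Otherwise, we could recursively extract from these differences a disjoint sequence on which $\nu$ is bounded away from $0$.

We show by induction on $\delta \leq \theta$ that $\nu$ is exhaustive on $\Cl[0,\delta)$. The case $\delta = 0$ is trivial. Let $(E_i)$ be a disjoint sequence in $\Cl[0,\delta)$.

Suppose that $\delta = \eta + 1$. For $v \in T_\eta$, let $E_i^v$ be the set of points that lie in $E_i$ once their $\eta$th coordinate is changed to $v$. For each $v$, these sets form a disjoint sequence in $\Cl[0,\eta)$. Since $E_i \subseteq \bigcup_v E_i^v$ and $T_\eta$ is finite, $\nu(E_i) \to 0$.

Suppose that $\delta$ is a limit. Fix $k \geq 1$ and $\epsilon > 0$, and write $N = N_k$. We choose ordinals $0 = a_0 < a_1 < \cdots < a_N < \delta$ and integers $m_0, \ldots, m_{N-1}$ recursively. Given $a_j$, put
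\[
P_{j,i} = \{ x \such \nu^{a_j}_{k+1}\bigl( (E_i)_{x,a_j} \bigr) > h_k \} \in \Cl[0,a_j).
\]
By the inductive hypothesis and \eqref{eqn:cauchy}, there is an $m_j$ such that the set $Q_j = \bigcup_{r \leq m_j} P_{j,r}$ satisfies
\[
\nu(P_{j,i} \setminus Q_j) \leq \epsilon/N \quad \text{for all } i.
\]
Choose $a_{j+1}$ strictly between $a_j$ and $\delta$ so that $E_r \in \Cl[0,a_{j+1})$ for all $r \leq m_j$.

Let $i$ be greater than every $m_j$. Then $E_i$ is contained in the union of
\[
X = E_i \cap \bigcap_{j<N} Q_j, \qquad
Y = E_i \setminus \bigcap_{j<N} P_{j,i}, \qquad
Z = \bigcup_{j<N} (P_{j,i} \setminus Q_j).
\]
Clearly $\nu(Z) \leq \epsilon$.

To bound $\nu(X)$, we apply Lemma~\ref{lem:exits} to the intervals $[a_j,a_{j+1})$. If $x \notin Q_j$, then $X_{x,a_j}$ is empty and we take $C = T$. If $x \in Q_j$, then $x \in P_{j,r}$ for some $r \leq m_j$, and we take $C = (E_r)_{x,a_j}$. This set belongs to $\Cl[a_j,a_{j+1})$, it is large enough by the definition of $P_{j,r}$, and it misses $X_{x,a_j}$ because $E_r \cap E_i = \emptyset$. So $\nu(X) \leq 2^{-k}$.

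To bound $\nu(Y)$, partition the complement of $\bigcap_j P_{j,i}$ according to the least $j$ for which $x \notin P_{j,i}$, and then according to the section $(E_i)_{x,a_j}$. Each piece $A$ belongs to $\Cl[0,a_j)$ for the relevant $j$. Moreover $E_i \cap A = A \cap B$, where $B$ is the relevant section, and
\[
\nu^{a_j}(B) \leq \nu^{a_j}_{k+1}(B) \leq h_k.
\]
So $\nu(Y) \leq h_k$ by Lemma~\ref{lem:average}.

Therefore $\limsup_i \nu(E_i) \leq 2^{-k} + h_k + \epsilon$, and $k$ and $\epsilon$ were arbitrary.
\end{proof}

The next lemma is what distinguishes $\nu$ from a measure. It says that a long list of predictions almost certainly includes a correct one, however large the sets $T_\xi$ may be.

\begin{lem}
\label{lem:guess}
Let $J \subseteq \theta$ have $N_k$ elements. For each $\xi \in J$, let $f_\xi \from T \to T_\xi$ depend on finitely many coordinates, all less than $\xi$. Then
\[
\nu \{ x \such x_\xi \neq f_\xi(x) \text{ for all } \xi \in J \} \leq 2^{-k}.
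\]
\end{lem}

\begin{proof}
Let $\xi < \theta$ and $v \in T_\xi$, and put $C = \{ y \such y_\xi = v \}$. We claim that $\phi^\xi_{k+1,p}(C) \geq 1/4$ for all $p \geq k$. Suppose that some family of cost less than $1/4$ covers $C$, and pick $x \in C$. Restrict each trap to $(x, \xi+1, \mathcal{J})$, where $\mathcal{J}$ is the set of its intervals not containing $\xi$. Each trap loses at most one interval, so by (W1) and (W2) the restrictions have cost less than $1/2$. They cover $C_{x,\xi+1} = T$, contrary to Proposition~\ref{prop:nonzero}.

Thus $\nu^\xi_{k+1}(C) \geq 1/4 > h_k$. Now apply Lemma~\ref{lem:exits} to the intervals $[\xi,\xi+1)$ for $\xi \in J$, using the set $\{ y \such y_\xi = f_\xi(x) \}$ at the point $x$.
\end{proof}

\section{Review of Maharam algebras}
\label{sec:review}

We collect here the standard facts needed to force with $\nu$, together with a criterion for the non-existence of measures. For Maharam algebras see \cite[\S393]{fremlin}, and for forcing and ultrapowers see \cite{jech}.

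An exhaustive submeasure $\nu$ on a Boolean algebra $\Cl$ gives a pseudometric $\nu(B \sd B')$. The associated metric completion $\BB$ is a complete Boolean algebra satisfying the countable chain condition, and $\nu$ extends by continuity to a strictly positive Maharam submeasure on it. We use the same letter for a member of $\Cl$ and its image in $\BB$.

Let $G \subseteq \BB$ be generic over the ground model $V$. We need two facts about $V[G]$.
\begin{enumerate}[(F1)]
\item Cardinals and cofinalities are preserved, and the continuum of $V[G]$ is at most $|\BB|^{\aleph_0}$ as computed in $V$.
\item If $(b_n) \in V$ is a sequence in $\BB$ with $\sum_n \nu(b_n) < \infty$, then $b_n \in G$ for only finitely many $n$.
\end{enumerate}
The first follows from the countable chain condition. The second is the Borel--Cantelli lemma: a Maharam submeasure is countably subadditive, so $\bigwedge_m \bigvee_{n \geq m} b_n = 0$.

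For the algebra of Section~\ref{sec:sub}, we identify each member of $\Cl$ with its finite description, so that it makes sense in any model. Then $G$ determines a \demph{generic point} $g \in \prod_\xi T_\xi$, characterised by
\[
g \in B \iff B \in G \qquad (B \in \Cl).
\]

The following criterion is well known. Its proof is a variant of Sierpi\'nski's argument about well-orderings of the reals, of a kind used by Kunen.

\begin{lem}
\label{lem:no-measure}
Suppose that every set of fewer than $2^{\aleph_0}$ reals is null, and that there is no measurable cardinal. Then no set carries a measure.
\end{lem}

\begin{proof}
Let $\mu$ be a probability measure on the power set of $\Omega$ that vanishes on points. An atom of $\mu$ would give a countably complete non-principal ultrafilter, and hence a measurable cardinal. So $\mu$ is atomless, and by repeated halving we obtain a measure-preserving map $f \from \Omega \to 2^\nat$.

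Well-order the reals in type $2^{\aleph_0}$. For each real $z$, choose an open set $O_z$ of measure less than $1/2$ containing $z$ and all its predecessors. Since $2^\nat$ has a countable base, the set
\[
E = \{ (\omega,y) \in \Omega \times 2^\nat \such y \in O_{f(\omega)} \}
\]
is a countable union of measurable rectangles. Its section at each $\omega$ has measure less than $1/2$. Its section at each $y$ has $\mu$-measure $1$, because it contains every $\omega$ for which $f(\omega)$ does not precede $y$. This contradicts Fubini's theorem.
\end{proof}

\section{Sequential cardinals via forcing}
\label{sec:main}

Everything is now in place for the main result.

\begin{thm}
\label{thm:main}
If ZFC is consistent with the existence of a measurable cardinal, then it is consistent with the conjunction of the following statements.
\begin{enumerate}[(i)]
\item There is a non-zero Maharam submeasure on the power set of the continuum that vanishes on points. In particular, $2^{\aleph_0}$ is sequential.
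\item No set carries a measure. That is, there are no real-valued measurable cardinals.
\end{enumerate}
\end{thm}

Before giving the proof, we describe the model and establish two of its properties. Let $\kappa$ be measurable in $V$. Carry out the construction of Section~\ref{sec:sub} with $\theta = \kappa$ and
\[
T_{\lambda + n} = \{0,1\}^n \qquad (\lambda \text{ zero or a limit},\ n \in \nat).
\]
By Propositions~\ref{prop:nonzero} and~\ref{prop:exhaustive}, $\nu$ is non-zero and exhaustive. Let $\BB$, $G$ and $g$ be as in Section~\ref{sec:review}. Note that $|\BB| \leq \kappa^{\aleph_0} = \kappa$.

\begin{prop}
\label{prop:null}
In $V[G]$, every set of fewer than $\kappa$ reals is null, and $2^{\aleph_0} = \kappa$.
\end{prop}

\begin{proof}
For each limit $\lambda < \kappa$, the set
\[
Z_\lambda = \{ y \in 2^\nat \such y \res n = g_{\lambda+n} \text{ for infinitely many } n \}
\]
is null, since $\sum_n 2^{-n} < \infty$. We show that each real $y \in V[G]$ belongs to $Z_\lambda$ for all sufficiently large $\lambda$.

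Take a sequence $(b_i) \in V$ in $\BB$ such that $y_i = 1$ if and only if $b_i \in G$. Working in $V$, choose $B_{n,i} \in \Cl$ with $\nu(b_i \sd B_{n,i}) \leq 2^{-n}$ for $i < n$, and put
\[
f_n(x) = \bigl( \chi_{B_{n,i}}(x) \bigr)_{i<n} \in \{0,1\}^n.
\]
By (F2), $f_n(g) = y \res n$ for all but finitely many $n$.

Let $\lambda < \kappa$ be any limit ordinal above the countably many coordinates on which the $f_n$ depend. For each $m$ and $k$, Lemma~\ref{lem:guess} gives
\[
\nu \{ x \such x_{\lambda+n} \neq f_n(x) \text{ whenever } m \leq n < m + N_k \} \leq 2^{-k}.
\]
By (F2), for fixed $m$ the point $g$ lies outside this set when $k$ is large. So $g_{\lambda+n} = f_n(g)$ for infinitely many $n$, and $y \in Z_\lambda$.

Since $\kappa$ is regular in $V[G]$, any set of fewer than $\kappa$ reals lies in a single $Z_\lambda$, and is null. In particular $2^{\aleph_0} \geq \kappa$, and (F1) gives the reverse inequality.
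\end{proof}

\begin{prop}
\label{prop:submeasure}
In $V[G]$, there is a non-zero Maharam submeasure $\Phi$ on the power set of $\kappa$ that vanishes on points.
\end{prop}

\begin{proof}
Let $j \from V \to M$ be an ultrapower embedding with critical point $\kappa$. Applying $j$ to our construction gives the same construction in $M$, of length $j(\kappa)$. Denote its ingredients by $\bar{\Cl}$, $\bar{\nu}$, $\bar{\nu}^a$ and $\bar{\BB} = j(\BB)$. The finite descriptions of members of $\Cl$ are fixed by $j$. So $\Cl = \bar{\Cl}[0,\kappa)$, and $\bar{\nu}$ agrees with $\nu$ on $\Cl$. We obtain $\Phi$ from a composite
\[
(\BB^\kappa)^V \xrightarrow{\ q\ } \bar{\BB} \xrightarrow{\ \psi\ } I.
\]

\emph{The first map.} For $f \from \kappa \to \BB$ in $V$, let $q(f) = j(f)(\kappa)$. This is a Boolean homomorphism. It sends the constant function with value $b$ to $j(b)$, and it sends any function supported at one point to $0$. It also respects null sequences:
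\begin{equation}
\label{eqn:q-null}
\text{if $(f_n) \in V$ and $\nu(f_n(\alpha)) \to 0$ for all $\alpha$, then $\bar{\nu}(q(f_n)) \to 0$.}
\end{equation}
Indeed, $F(\alpha) = (\nu(f_n(\alpha)))_n$ defines a map $F \from \kappa \to d_0$. By elementarity $j(F)(\kappa)$ is a null sequence, and it is equal to $(\bar{\nu}(q(f_n)))_n$.

\medskip
\emph{The second map.} In $V[G]$, define a submeasure $\psi$ on $\bar{\Cl}$ by
\[
\psi(B) = \bar{\nu}^\kappa(B_{g,\kappa}).
\]
This makes sense because a section at time $\kappa$ involves only the coordinates of the point below $\kappa$. By Proposition~\ref{prop:nonzero} in $M$, we have $\psi(1) \geq 1/2$. We claim that for every sequence $(B_n) \in V$ in $\bar{\Cl}$,
\begin{equation}
\label{eqn:summable}
\sum_n \bar{\nu}(B_n) < \infty \quad \text{implies} \quad \sum_n \psi(B_n) < \infty.
\end{equation}
To see this, put $\epsilon_n = \bar{\nu}(B_n) + 2^{-n}$ and
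\[
D_n = \{ x \such \bar{\nu}^\kappa((B_n)_{x,\kappa}) > 2\epsilon_n \} \in \Cl.
\]
Lemma~\ref{lem:markov}, applied in $M$, gives $\nu(D_n) \leq 2\epsilon_n$. By (F2), for all large $n$ we have $g \notin D_n$, that is, $\psi(B_n) \leq 2\epsilon_n$.

We now extend $\psi$ to $\bar{\BB}$. Say that a sequence $(B_n) \in V$ in $\bar{\Cl}$ \emph{approximates} $c \in \bar{\BB}$ if $\sum_n \bar{\nu}(c \sd B_n) < \infty$. Every $c$ has such a sequence. By \eqref{eqn:summable}, $\sum_n \psi(B_n \sd B_{n+1}) < \infty$, so we may put
\[
\psi(c) = \lim_n \psi(B_n).
\]
By \eqref{eqn:summable} again, this does not depend on the approximating sequence. Suppose that $c \leq c' \vee c''$, with approximating sequences $(B_n)$, $(B'_n)$ and $(B''_n)$. Applying \eqref{eqn:summable} to the sets $B_n \setminus (B'_n \cup B''_n)$ gives $\psi(c) \leq \psi(c') + \psi(c'')$. So $\psi$ is a submeasure on $\bar{\BB}$. It has two further properties.
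\begin{enumerate}[(a)]
\item If $b \in \BB \setminus G$, then $\psi(j(b)) = 0$.
\item If $(c_n) \in V$ is a decreasing sequence in $\bar{\BB}$ with $\bar{\nu}(c_n) \to 0$, then $\psi(c_n) \to 0$.
\end{enumerate}

For (a), choose $(B_n) \in V$ in $\Cl$ with $\sum_n \nu(b \sd B_n) < \infty$. This sequence approximates $j(b)$. By (F2), for all large $n$ we have $g \notin B_n$, and so $(B_n)_{g,\kappa} = \emptyset$.

For (b), pass in $V$ to a subsequence with $\bar{\nu}(c_n) \leq 2^{-n}$. Still in $V$, choose $B_{n,m} \in \bar{\Cl}$ with $B_{n,0} = \emptyset$ and $\bar{\nu}(c_n \sd B_{n,m}) \leq 2^{-n-m}$. Then
\[
\sum_n \psi(c_n) \leq \sum_{n,m} \psi(B_{n,m} \sd B_{n,m+1}) < \infty
\]
by \eqref{eqn:summable}. So $\psi(c_n) \to 0$ along the subsequence, and hence along the original decreasing sequence.

\medskip
\emph{The composite.} Every $X \subseteq \kappa$ in $V[G]$ is of the form
\[
f^G = \{ \alpha < \kappa \such f(\alpha) \in G \}
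\]
for some $f \from \kappa \to \BB$ in $V$. Define
\[
\Phi(f^G) = \psi(q(f)).
\]
To see that this is well defined, suppose that $f_1^G = f_2^G$, and let $b = \bigvee_\alpha (f_1(\alpha) \sd f_2(\alpha))$. Then $b \notin G$ by genericity, and $q(f_1) \sd q(f_2) \leq j(b)$. So $\psi(q(f_1)) = \psi(q(f_2))$ by (a).

Since $q$ and $f \mapsto f^G$ are Boolean homomorphisms, $\Phi$ is a submeasure. It vanishes on points, and $\Phi(\kappa) \geq 1/2$.

Finally, let $(X_n) \in V[G]$ be a decreasing sequence of subsets of $\kappa$ with empty intersection. From a name for this sequence we obtain $(e_n) \in V$ with $X_n = e_n^G$. Put
\[
f_n(\alpha) = \bigwedge_{m \leq n} e_m(\alpha) \ \setminus \ \bigwedge_{m \in \nat} e_m(\alpha).
\]
Then $f_n^G = X_n$ by genericity. For each $\alpha$, the sequence $f_n(\alpha)$ decreases to $0$ in $\BB$, so $\nu(f_n(\alpha)) \to 0$. By \eqref{eqn:q-null} and (b), $\Phi(X_n) = \psi(q(f_n)) \to 0$.
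\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $V[G]$ has no measurable cardinal, take it as our model. Otherwise, let $\lambda$ be its least measurable cardinal, and take the sets in $V[G]$ of rank less than $\lambda$. Since $\lambda$ is inaccessible and $\kappa = 2^{\aleph_0}$, this is a model of ZFC without measurable cardinals that contains $\Phi$ and all sets of reals.

In either case, Proposition~\ref{prop:null} and Lemma~\ref{lem:no-measure} give (ii), and Proposition~\ref{prop:submeasure} gives the submeasure in (i). It remains to check that $\Phi$ makes $\kappa$ sequential. If $X_n \to X$ in $2^\kappa$, then the sets $Y_n = \bigcup_{m \geq n} (X_m \sd X)$ decrease to $\emptyset$, and so
\[
|\Phi(X_n) - \Phi(X)| \leq \Phi(Y_n) \to 0.
\]
But $\Phi$ is not continuous, because it is non-zero and vanishes on the finite sets, which are dense in $2^\kappa$.
\end{proof}

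Together with the positive result under Martin's axiom \cite{antonovskiiChudnovsky}, this shows that the question of Keisler and Tarski is independent of ZFC, provided that a measurable cardinal is consistent.

We end by stating the result in terms of operators. Following \cite{avery}, say that $S \from I^\Omega \to I$ \demph{respects limits} if $S(f_n) \to 0$ whenever $f_n \to 0$ pointwise.

\begin{cor}
In the model of Theorem~\ref{thm:main}:
\begin{enumerate}[(i)]
\item For every set $\Omega$, every affine, weakly averaging operator $I^\Omega \to I$ that respects limits is a countable convex combination of evaluations.
\item If $|\Omega| = 2^{\aleph_0}$, there is an order-preserving, subadditive, weakly averaging operator $I^\Omega \to I$ that respects limits and vanishes on all functions of countable support.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By \cite[Section~3]{avery}, such an operator is integration against a probability measure on the power set of $\Omega$. Subtracting the point masses leaves a measure that vanishes on points, and this is zero by Theorem~\ref{thm:main}~(ii).

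(ii) Rescale $\Phi$ so that $\Phi(\Omega) = 1$, and take the Ky Fan functional
\[
S(f) = \inf \{ r \in I \such \Phi\{f > r\} \leq r \}.
\]
It is order-preserving and weakly averaging. It is subadditive, whenever the sum of the two functions lies in $I^\Omega$, because
\[
\{f + f' > r + r'\} \subseteq \{f > r\} \cup \{f' > r'\}.
\]
If $f_n \to 0$ pointwise and $r > 0$, then $\Phi\{f_n > r\} \to 0$ by sequential continuity, so $S(f_n) \leq r$ for all large $n$. Sequential continuity also shows that $\Phi$ vanishes on countable sets, so $S$ vanishes on functions of countable support.
\end{proof}

\end{document}
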